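\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\bD}{\mathbf D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\tA}{\tilde A}
\newcommand{\td}{\tilde d}
\newcommand{\msc}{m_{\mathrm{sc}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\begin{center}
{\Large\bf Rigidity and edge universality of random regular graphs\\[3pt] of every degree}
\end{center}
\begin{center}
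Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $\lambda_1\geq\cdots\geq\lambda_N$ be the adjacency eigenvalues of a uniformly chosen $d$-regular graph on $N$ vertices. We prove that
\[
N^{2/3}\bigg(\frac{\lambda_2+d/N}{\sqrt{(d-1)(N-d-2)/N}}-2\bigg)\overset{d}{\longrightarrow}\mathrm{TW}_1
\]
whenever $\min(d,N-d)\to\infty$, at any rate. Together with the fixed-degree theorem of Huang, McKenzie and Yau, this gives edge universality for all $3\leq d\leq N-4$. For $1\ll d\leq N/2$ we also prove optimal rigidity of all nontrivial eigenvalues, and we show that the graph is Ramanujan with probability $F_1(dN^{-1/3})^2+o(1)$, where $F_1$ is the distribution function of $\mathrm{TW}_1$.
\end{abstract}

\section{Introduction}

Let $A$ be the adjacency matrix of a uniformly chosen simple $d$-regular graph on $N$ vertices, where $Nd$ is even and $3\leq d\leq N-4$. Its eigenvalues are $d=\lambda_1\geq\lambda_2\geq\cdots\geq\lambda_N$. The quantity $\max\{\lambda_2,|\lambda_N|\}$ governs the expansion of the graph, which is called \emph{Ramanujan} when this quantity is at most $2\sqrt{d-1}$.

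The first-order behaviour of $\lambda_2$ and $\lambda_N$ is known in all degrees, by Friedman \cite{Fri} for fixed $d$ and by \cite{BHKY,Sar,He} for growing $d$. Their fluctuations are expected to be those of the Gaussian Orthogonal Ensemble (GOE); see \cite{MNS}. This \emph{edge universality} has been proved in three separate ranges, where $\varepsilon>0$ is fixed:
\begin{itemize}
\item fixed $d\geq3$, by Huang, McKenzie and Yau \cite{HMY};
\item $N^\varepsilon\leq d\leq N^{1/3-\varepsilon}$, by Huang and Yau \cite{HY}, after Bauerschmidt, Huang, Knowles and Yau \cite{BHKY} had treated $N^{2/9+\varepsilon}\leq d\leq N^{1/3-\varepsilon}$;
\item $N^{2/3+\varepsilon}\leq d\leq N/2$, by He \cite{He}.
\end{itemize}
The edge is located at $2\sqrt{d-1}$ in the first two ranges and at $2\sqrt{d(N-d)/N}-d/N$ in the third. These works leave out $1\ll d\leq N^{o(1)}$ and $N^{1/3-o(1)}\leq d\leq N^{2/3+o(1)}$. A centering for all degrees was proposed in \cite[Conjecture 1.5]{He}. It corresponds to the normalization
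\begin{equation}\label{norm}
\td:=N-1-d,\qquad q:=\sqrt{\frac{(d-1)(\td-1)}{N}},\qquad \nu_k:=\frac{\lambda_k+d/N}{q}\quad(2\leq k\leq N).
\end{equation}

In this paper we treat all growing degrees by one argument. Our first result says that the $\nu_k$ follow the Kesten--McKay law
\[
\mu_d(\dd x):=\Big(1+\frac1{d-1}-\frac{x^2}{d}\Big)^{-1}\frac{\sqrt{(4-x^2)_+}}{2\pi}\,\dd x
\]
with optimal precision, even when the graph is dense. Define $\gamma_k$ by $\mu_d([\gamma_k,2])=(k-1)/N$.

\begin{theorem}\label{thm:rig}
Suppose that $d=d(N)\to\infty$ and $d\leq N/2$. Fix $\varepsilon,D>0$.

\emph{(i)} With probability $1-O(N^{-D})$, we have for all $2\leq k\leq N$
\[
|\nu_k-\gamma_k|\leq N^{-2/3+\varepsilon}\min(k-1,N+1-k)^{-1/3}.
\]

\emph{(ii)} Uniformly for $1\leq s\leq N^{2/3}$, we have $\P\big(\max_k|\nu_k|\geq2+sN^{-2/3}\big)=O(s^{-D})$.
\end{theorem}

Our second result identifies the fluctuations at the edge. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the points of the $\mathrm{Airy}_1$ process. This is the limit of $N^{2/3}(\mu-2)$, where $\mu$ runs over the eigenvalues of a GOE matrix with limiting spectrum $[-2,2]$. In particular $\mathfrak a_1$ has the Tracy--Widom distribution function $F_1$.

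\begin{theorem}\label{thm:univ}
Let $d=d(N)$ be any sequence with $3\leq d\leq N-4$. Put $d_*:=\min(d,\td)$ and $c_*:=d_*(d_*-1)/(d_*-2)^2$. For every fixed $k$, each of the vectors
\[
\big((c_*N)^{2/3}(\nu_{i+1}-2)\big)_{i=1}^k\qquad\text{and}\qquad\big((c_*N)^{2/3}(-\nu_{N+1-i}-2)\big)_{i=1}^k
\]
converges in distribution to $(\mathfrak a_i)_{i=1}^k$. If $d_*\to\infty$, then $c_*\to1$ and the two vectors are asymptotically independent.
\end{theorem}

The case of bounded $d_*$, including the factor $c_*$, is \cite[Theorem 1.2]{HMY}, and we only quote it. What we prove is the case $d_*\to\infty$. Thus \cite[Conjecture 1.5]{He} holds with no additional shift, once its scale is corrected by $c_*$ in bounded degree.

For fixed $d$, the graph is Ramanujan with limiting probability $F_1(0)^2\approx0.69$ \cite{HMY}. For $N^{2/3+\varepsilon}\leq d\leq N/2$ this probability tends to one \cite{He}. A transition at $N\asymp d^3$ was predicted in \cite[Conjecture 1.6]{He}. We confirm its location and find its profile.

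\begin{corollary}\label{cor}
Suppose that $d\to\infty$ and $d\leq N/2$. Then
\[
\P\big(\max\{\lambda_2,|\lambda_N|\}<2\sqrt{d-1}\big)=F_1(dN^{-1/3})^2+o(1).
\]
If moreover $d\geq N^{1/3+\varepsilon}$, this probability is $1-O(N^{-D})$ for every fixed $D$.
\end{corollary}

The proofs combine Green functions with switchings, a method that goes back to \cite{BKY} and was developed in \cite{BHKY,He}. At the edge, the self-consistent equation is needed with error $o(N^{-2/3})$. An expansion in $d^{-1/2}$ requires more and more terms as $d$ decreases, and no fixed order suffices for $d=N^{o(1)}$. We work instead with the exact ratio $1-R/q^2$ of the characteristic polynomials after and before one switching. The average of $R$ over all switchings equals an explicit quadratic polynomial in the Stieltjes transform, up to $O(1/N)$ and terms quadratic in the fluctuations of the Green function entries (Lemma \ref{lem:R}). This statement is deterministic, and it holds for sparse and dense graphs alike. The quadratic terms satisfy a closed inequality which loses only a constant factor (Lemma \ref{lem:var}). Consequently a gain of $d^{-1/2}$ makes an error negligible, however slowly $d$ grows. The a priori bound on the Green function for small $d$ comes from a short counting argument.

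Several ingredients are borrowed. We identify the limit through the theorem of Bourgade and Huang \cite{BH} that loop equations characterize the Airy process. Microscopic loop equations for regular graphs were derived in \cite{HMY} at the edge for fixed $d$, and in \cite{BH} in the bulk for growing $d$. The exact rank-two resolvent identity for a switching is used by He, Huang and Wang \cite{HHW} in the bulk for fixed $d$. Our moment bound is a recursive moment estimate as in \cite{LS,He}, carried out without loss of $N^\varepsilon$ in the manner of \cite{BMP}. The results that we use as inputs are stated in Theorems \ref{thm:inputs} and \ref{thm:BH}.

Section \ref{sec2} sets up the switchings, and Section \ref{sec3} contains the deterministic estimates. We prove a weak local law in Section \ref{sec4} and the strong self-consistent equation in Section \ref{sec5}. The main results are deduced in Section \ref{sec6}.

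\subsection*{Conventions}
Unless stated otherwise, $d\to\infty$, $d\leq N/2$ and $N$ is large. Hence $\td\asymp N$ and $q\asymp\sqrt d\to\infty$. We write $p:=d/N$ and $\theta:=(d-1)/d$. The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, may depend on fixed parameters, but not on $N$, on vertices or on spectral parameters. An event has \emph{very high probability} if its complement has probability $O(N^{-D})$ for every fixed $D$. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_n$ for the norm of $L^n(\P)$.

\section{Switchings and their averages}\label{sec2}

Let $J$ be the all-ones matrix, and set
\[
\Pi:=I-J/N,\qquad B:=A-pJ,\qquad\tA:=J-I-A=(\td/N)J-B-\Pi.
\]
Then $BJ=0$, and $\tA$ is the adjacency matrix of the complementary graph. A quadruple $\sigma=(i,j,k,l)$ is a \emph{switching} of $A$ if
\[
\chi_\sigma:=A_{ij}A_{kl}\tA_{ik}\tA_{jl}
\]
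equals one. Its four vertices are then distinct. Put
\[
u:=e_i-e_l,\qquad v:=e_j-e_k,\qquad A':=A-uv^T-vu^T,\qquad\sigma':=(i,k,j,l).
\]
The graph $A'$ has the edges $ik,jl$ in place of $ij,kl$. It is simple and $d$-regular, and $\sigma'$ is a switching of $A'$ which leads back to $A$. Both $\chi_\sigma$ and $A'$ are unchanged when $\sigma$ is replaced by
\begin{equation}\label{sym}
(j,i,l,k),\qquad(k,l,i,j)\qquad\text{or}\qquad(l,k,j,i).
\end{equation}
For a function $f=f(A,\sigma)$ we write $f':=f(A',\sigma')$; a prime never denotes a derivative. We average over switchings by
\[
\av f_i:=\frac{N}{(d\td)^2}\sum_{j,k,l}\chi_\sigma f,\qquad\av f:=\frac1N\sum_i\av f_i.
\]
Since $\chi_\sigma\leq A_{ij}A_{kl}$, we always have
\begin{equation}\label{crude}
\av{|f|}_i\leq\frac{C}{Nd^2}\sum_{j,k,l}A_{ij}A_{kl}|f|.
\end{equation}

\begin{lemma}\label{lem:inv}
For all functions $f,h$ and every vertex $i$, we have $\E\av f_i=\E\av{f'}_i$ and
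\begin{equation}\label{ibp}
2\E\av{fh}=\E\av{(f+f')h}+\E\av{f'(h'-h)}.
\end{equation}
\end{lemma}
\begin{proof}
The map $(A,\sigma)\mapsto(A',\sigma')$ is an involution of the set of pairs with $\chi_\sigma=1$, and it fixes $i$. As $A$ is uniform, this gives the first claim. Hence $2\E\av{fh}=\E\av{fh+f'h'}$, which is \eqref{ibp}.
\end{proof}

The next lemma is a form of McKay's switching method \cite{McK}.

\begin{lemma}\label{lem:count}
Let $\cB_0$ be a set of $d$-regular graphs, and let $\cB_n$ consist of the graphs reached from $\cB_0$ by at most $n$ switchings. Let $f\geq0$ and $\alpha,\beta>0$. If $\av f\leq\alpha$ and $\av{f'}\geq\beta$ on $\cB_n$, then $\P(\cB_0)\leq(\alpha/\beta)^n$. The same holds with $\av\cdot_i$ in place of $\av\cdot$.
\end{lemma}
\begin{proof}
For $0\leq r<n$, Lemma \ref{lem:inv} gives
\[
\beta\,\P(\cB_r)\leq\E\av{\mathbf 1(A\in\cB_r)f'}=\E\av{\mathbf 1(A'\in\cB_r)f}\leq\alpha\,\P(\cB_{r+1}).\qedhere
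\]
\end{proof}

\begin{lemma}\label{lem:marg}
We have the identities
\begin{align}
\sum_{k,l}\chi_\sigma&=A_{ij}\big(d\td^2/N+(B^3+2B^2+B)_{ij}\big),\label{mij}\\
\sum_{j,l}\chi_\sigma&=\tA_{ik}\big(d^2\td/N-(B^3+B^2)_{ik}\big),\label{mik}\\
\sum_{j,k}\chi_\sigma&=\big(d\td/N-(B^2+B)_{il}\big)^2.\label{mil}
\end{align}
If $\|B\|=O(q)$, then $\av1_i=1+O(1/N)$, and for every vector $f$,
\begin{equation}\label{marg}
\av{f_j}_i=\frac1d\sum_jA_{ij}f_j\big(1+O(q/N)\big),\qquad\av{f_k}_i=\frac1{\td}\sum_k\tA_{ik}f_k\big(1+O(1/q)\big).
\end{equation}
\end{lemma}
\begin{proof}
The three sums equal $A_{ij}(\tA A\tA)_{ij}$, $\tA_{ik}(A\tA A)_{ik}$ and $(A\tA)_{il}^2$. Expanding with $BJ=\Pi J=0$ gives the identities, and \eqref{marg} follows from $(B^r)_{ab}=O(q^r)$. The sum of \eqref{mil} over $l$ is $(d\td)^2/N+O(q^4)$, which gives the estimate of $\av1_i$.
\end{proof}

\section{Green function: deterministic estimates}\label{sec3}

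Let $H:=(A+pI)/q$. For $z=E+\ii\eta$ with $\eta>0$ we remove the trivial eigenvalue as in \cite{BHKY}, and define
\[
G\equiv G(z):=\Pi(H-z)^{-1}\Pi,\qquad m\equiv m(z):=\frac1N\tr G=\frac1N\sum_{k=2}^N\frac1{\nu_k-z}.
\]
The matrix $G$ is symmetric, and
\begin{equation}\label{basic}
GJ=0,\qquad AG=BG=q\Pi+(qz-p)G,\qquad\sum_b|G_{ab}|^2=\frac{\im G_{aa}}{\eta}.
\end{equation}
The last relation is the Ward identity. We set
\[
x_a:=G_{aa}-m,\qquad X:=\frac1N\sum_a|x_a|^2,\qquad\Phi:=\frac{\im m}{N\eta}+\frac1N,
\]
and for fixed $\delta\in(0,1/100)$,
\[
\bD_\delta:=\{E+\ii\eta:\ |E|\leq\delta^{-1},\ N^{-1+\delta}\leq\eta\leq\delta^{-1}\}.
\]
We say that $A$ is \emph{$L$-tame at $z$} if $\|B\|\leq Lq$ and $\max_{a,b}|G_{ab}(z)|\leq L$.

Throughout this section, $L$ is fixed, $z\in\bD_\delta$, and $A$ is a deterministic graph which is $L$-tame at $z$. By induction from \eqref{basic}, for each fixed $r$,
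\begin{equation}\label{BG}
(B^rG)_{ab}=O(q^r),\qquad(\tA G)_{ab}=O(q).
\end{equation}

\subsection{Averages}

\begin{lemma}\label{lem:av}
We have
\begin{gather}
q\av{G_{ij}-G_{ik}}_i=\theta(1+zG_{ii})+O(1/N),\qquad\av{G_{il}}=O(1/N),\label{av1}\\
\frac1N\sum_i\big(|\av{x_j}_i|^2+|\av{x_k}_i|^2\big)\leq CX/q^2,\label{av2}\\
|\av{x_iG_{jk}}|+|\av{G_{il}G_{jk}}|\leq C(X+\Phi)/q+C/N.\label{av3}
\end{gather}
If $A$ is also $L$-tame at $\zeta\in\bD_\delta$, and $(y_{kl})$ is any matrix, then
\begin{equation}\label{av4}
\begin{aligned}
|\av{G_{ik}(z)G_{jl}(\zeta)}|&\leq C\big(\Phi(z)+\Phi(\zeta)\big)/q+C/N,\\
|\av{G_{ik}y_{kl}}|&\leq C\big(\Phi^{1/2}/q+N^{-1/2}\big)\av{|y_{kl}|^2}^{1/2}.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{mij}, \eqref{mik} and $A_{ia}+\tA_{ia}=1-\delta_{ia}$, the sum $\sum_{j,k,l}\chi_\sigma(G_{ij}-G_{ik})$ equals
\[
\frac{d\td}N\big((\td A-d\tA)G\big)_{ii}+\sum_{a\neq i}(B^3+B^2)_{ia}G_{ia}+\sum_aA_{ia}(B^2+B)_{ia}G_{ia}.
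\]
The second term is $O(q^3)$ by \eqref{BG}. The third is at most $L\sqrt d\,\|B^2+B\|=O(q^3)$ by Cauchy--Schwarz. Since $\td A-d\tA=NqH-A-dJ$, the first term is $d\td q\,(1+zG_{ii}+O(1/N))$. We multiply by $qN/(d\td)^2$ and use $Nq^2/(d\td)=\theta(1-1/\td)$ to get the first part of \eqref{av1}. For the second part, \eqref{mil} and $GJ=0$ give
\[
(d\td)^2\av{G_{il}}=-\frac{2d\td}N\tr\big((B^2+B)G\big)+O\big(\tr(B^2+B)^2\big)=O(Nd^2).
\]

The vector $x=(x_a)$ has sum zero, so $\|Ax\|+\|\tA x\|\leq Cq\|x\|$. The matrices $A/d$ and $\tA/\td$ have norm one. Hence \eqref{av2} follows from \eqref{marg} and $q/N\leq C/q$.

For the remaining bounds, fix $k,l$ and write $A_{ij}=p+B_{ij}$. For any vectors $f,h$ this gives
\begin{equation}\label{mix}
\sum_{i,j}A_{ij}\tA_{ik}\tA_{jl}f_ih_j=p\,(\tA f)_k(\tA h)_l+O(q\|f\|\|h\|).
\end{equation}
The vectors may depend on $k,l$. The average $\av{f_ih_j}$ is $O(1/(Nd))$ times the mean of \eqref{mix} over the $Nd$ oriented edges $kl$. Let $f$ be one of $x$, $Ge_k$, $Ge_l$. Then $|(\tA f)_k|^2$ and $|(\tA f)_l|^2$ have mean $O(q^2)$, by \eqref{BG} and $X=O(1)$. The mean of $\|f\|^2$ is $NX$ in the first case, and at most $N\Phi$ in the other two by the Ward identity. As $pq^2/(Nd)=O(1/N)$, Cauchy--Schwarz yields \eqref{av3} and the first line of \eqref{av4}.

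Finally take $f=Ge_k$ and $h_j=y_{kl}$ for all $j$. Then \eqref{mix} is $O(dq+q\sqrt N\|Ge_k\|)|y_{kl}|$. By \eqref{marg} and \eqref{sym}, the mean of $|y_{kl}|^2$ is comparable to $\av{|y_{kl}|^2}$. Since $q/N\leq N^{-1/2}$, the second line of \eqref{av4} follows.
\end{proof}

\subsection{The effect of one switching}

Let $G'$ be the Green function of $A'$. The symbol $G'_{ab}$ always denotes its $(a,b)$ entry, so that for instance $(G_{ik})'=G'_{ij}$. Since $\Pi u=u$ and $\Pi v=v$, the Woodbury formula reads
\[
G'-G=q^{-1}G\,(u,v)\big(I_2-q^{-1}(v,u)^TG\,(u,v)\big)^{-1}(v,u)^TG.
\]
The $2\times2$ inverse is bounded because $q\to\infty$. Using the Ward identity for the second bound, we obtain
\begin{equation}\label{step}
\max_{a,b}|G'_{ab}-G_{ab}|\leq\frac Cq,\qquad|m'-m|\leq\frac1N\sum_a|G'_{aa}-G_{aa}|\leq\frac{C\phi}q,\qquad\phi:=\sum_{a\in\sigma}\frac{\im G_{aa}}{N\eta}.
\end{equation}
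Also $\|B'-B\|=2$. Thus, for large $N$, any fixed number of switchings leads to a graph which is $2L$-tame at $z$.

The typical value of $G$ on an edge will be $g:=\frac q2\big(1-\sqrt{1+4m^2/q^2}\big)$, with the principal square root. It satisfies
\begin{equation}\label{g}
qg+m^2-g^2=0,\qquad g=O(1/q),\qquad|g'-g|\leq C|m'-m|/q.
\end{equation}
We measure errors with
\begin{gather*}
\omega:=|G_{ik}|+|G_{il}|+|G_{jk}|+|G_{jl}|+\phi,\qquad\xi:=\sum_{a\in\sigma}|x_a|,\\
\psi:=\omega+\omega'+\xi/q,\qquad\rho:=\omega+\omega'+\xi.
\end{gather*}
Explicitly, $\omega'=|G'_{ij}|+|G'_{il}|+|G'_{jk}|+|G'_{kl}|+\phi'$. All these quantities are $O(1)$ and are invariant under \eqref{sym}. By \eqref{crude}, the Ward identity and Lemma \ref{lem:marg},
\begin{equation}\label{ward}
\av{\omega^2}\leq C\Phi,\qquad\av{\xi^2}\asymp X.
\end{equation}

\begin{lemma}\label{lem:point}
For every switching we have
\begin{equation}\label{pt1}
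|G_{ij}-g|+|G_{kl}-g|+|G'_{ik}-g|+|G'_{jl}-g|+q\max_{a\in\sigma}|G'_{aa}-G_{aa}|\leq C\psi
\end{equation}
and
\begin{equation}\label{pt2}
\begin{aligned}
q(G_{ij}-g-G'_{ij})&=-mx_i-G_{ii}x_j+O(\psi),\\
q(G'_{ik}-g-G_{ik})&=-mx_i-G_{ii}x_k+O(\psi).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
The resolvent identity gives
\begin{equation}\label{res}
q(G_{ab}-G'_{ab})=-(G_{ai}-G_{al})(G'_{jb}-G'_{kb})-(G_{aj}-G_{ak})(G'_{ib}-G'_{lb}).
\end{equation}
Let $Y$ be the sum of $\omega+\omega'$ and the first four terms of \eqref{pt1}. For $a=b=i$, the right side of \eqref{res} is
\[
G_{ii}G'_{ik}-G_{ij}G'_{ii}+O(\omega+\omega')=g(G_{ii}-G'_{ii})+O(Y).
\]
By \eqref{sym}, it follows that $q|G'_{aa}-G_{aa}|\leq CY$ for all $a\in\sigma$. For $(a,b)=(i,j)$ and $(i,k)$ we now get
\begin{align*}
q(G_{ij}-G'_{ij})&=-G_{ii}G'_{jj}+G_{ij}G'_{jl}+O(Y)=-G_{ii}G_{jj}+g^2+O(Y),\\
q(G'_{ik}-G_{ik})&=-G_{ii}G'_{kk}+G_{ij}G'_{ik}+O(Y)=-G_{ii}G_{kk}+g^2+O(Y).
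\end{align*}
Since $g^2-qg=m^2$ and $m^2-G_{ii}G_{aa}=-mx_i-G_{ii}x_a$, this is \eqref{pt2} with $Y$ in place of $\psi$. These two relations and their images under \eqref{sym} show that $Y\leq C(\omega+\omega')+C(\xi+Y)/q$. Hence $Y\leq C\psi$.
\end{proof}

\subsection{The determinant ratio}

Write $G_{uv}:=u^TGv$, and similarly $G_{uu}$ and $G_{vv}$. Define
\[
R:=2qG_{uv}+G_{uu}G_{vv}-G_{uv}^2,\qquad\Gamma:=G_{uv}-2g=(G_{ij}-g)+(G_{kl}-g)-G_{ik}-G_{jl}.
\]
The function $R$ is analytic in $z$, and
\[
\Delta:=\frac{\det(H'-z)}{\det(H-z)}=\det\big(I_2-q^{-1}(v,u)^TG\,(u,v)\big)=1-\frac R{q^2}.
\]
From $\Delta\Delta'=1$ and $m'-m=-\partial_z\Delta/(N\Delta)$ we obtain the exact identities
\begin{equation}\label{exact}
R'=-\frac R\Delta,\qquad R+R'=-\frac{R^2}{q^2\Delta},\qquad m'-m=\frac{\partial_zR}{Nq^2\Delta}.
\end{equation}
Our self-consistent polynomial is
\begin{equation}\label{P}
P\equiv P(z):=\theta(1+zm)+m^2-\frac\theta d(1+zm)^2.
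\end{equation}

\begin{lemma}\label{lem:R}
We have $\Gamma=O(\rho)$, $R=2q\Gamma+O(\rho)$, $\Delta=1+O(1/q)$, and
\begin{equation}\label{avR}
\av R=4P-\av{\Gamma^2}+\av\Gamma^2+O\big((X+\Phi)/q+1/N\big).
\end{equation}
In particular, $\av R=4P+O(\av{\rho^2}+\Phi)$.
\end{lemma}
\begin{proof}
The bound on $\Gamma$ follows from \eqref{pt1}. We have
\[
G_{uu}=2m+x_i+x_l-2G_{il},\qquad G_{vv}=2m+x_j+x_k-2G_{jk}.
\]
By \eqref{g}, $R=2q\Gamma+(G_{uu}G_{vv}-4m^2)-(G_{uv}^2-4g^2)$. This gives the claims on $R$ and $\Delta$.

We now average the three terms in the definition of $R$, using \eqref{sym} and $\av1_i=1+O(1/N)$. By \eqref{av1},
\[
q\av{G_{uv}}=2q\av{G_{ij}-G_{ik}}=2\theta(1+zm)+O(1/N).
\]
Since $\theta^2/q^2=\theta/d+O(1/N)$, it follows that
\[
\av{G_{uv}^2}=\av{G_{uv}}^2+\av{\Gamma^2}-\av\Gamma^2+O(1/N)=\frac{4\theta}d(1+zm)^2+\av{\Gamma^2}-\av\Gamma^2+O(1/N).
\]
Finally,
\[
\av{G_{uu}G_{vv}}=4m^2\av1+8m\av{x_i-G_{il}}+2\av{x_i(x_j+x_k)}-8\av{x_iG_{jk}}+4\av{G_{il}G_{jk}}.
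\]
Here $\av{x_i}=O(1/N)$, because $\sum_ix_i=0$. By \eqref{av1}--\eqref{av3}, the right side is $4m^2+O((X+\Phi)/q+1/N)$. This proves \eqref{avR}, and the last claim follows from \eqref{ward}.
\end{proof}

\section{Weak local law}\label{sec4}

We use two known estimates.

\begin{theorem}\label{thm:inputs}
\emph{(i) (\cite[Theorem 1.1]{CGJ} for $d\leq N^{2/3}$, and \cite[Theorem A]{TY} for larger $d$.)} For every $D>0$ there is $L>0$ such that $\P(\|B\|>Lq)=O(N^{-D})$.

\emph{(ii) (\cite[Theorem 4.2]{He}.)} Fix $\tau,\varepsilon>0$ and $0<\delta<\tau/10$, and suppose that $N^\tau\leq d\leq N/2$. Let $q_0:=\sqrt{d(N-d)/N}$ and $G^0(z):=\Pi(A/q_0-z)^{-1}\Pi$. Then, uniformly in $z\in\bD_\delta$, with very high probability
\[
\max_{a,b}|G^0_{ab}(z)-\delta_{ab}\msc(z)|\leq N^\varepsilon\big((N\eta)^{-1/4}+d^{-1/4}\big),
\]
where $\msc$ is the Stieltjes transform of the semicircle law on $[-2,2]$.
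\end{theorem}

The local laws of \cite{BKY} and of \cite{BHY,HY2} concern $d\gg(\log N)^4$ and fixed $d$ respectively. We need the following weaker statement for every sequence $d\to\infty$. Put $Q:=I+(z+m)G$.

\begin{proposition}\label{prop:weak}
Fix $\delta$ and $\varepsilon\in(0,1/2]$. With very high probability, $\max_{a,b}|Q_{ab}|\leq\varepsilon$ for all $z\in\bD_\delta$.
\end{proposition}

Note that for $z\in\bD_\delta$,
\begin{equation}\label{QtoG}
\max_{a,b}|Q_{ab}|\leq\tfrac12\quad\Longrightarrow\quad|1+zm+m^2|\leq\tfrac12\quad\text{and}\quad\max_{a,b}|G_{ab}|\leq10/\delta.
\end{equation}
Indeed, the first bound follows by averaging the diagonal of $Q$. It implies $|m|\leq|z|+2$ and $|z+m|^{-1}\leq2|m|$, whence $|G_{ab}|\leq3(|z|+2)$.

\begin{proof}[Proof of Proposition \ref{prop:weak}]
We have $G(z)=(q/q_0)G^0((qz-p)/q_0)$, where $q/q_0\to1$ and $p/q_0\to0$. Moreover, $G$ is $N^2$-Lipschitz on $\bD_\delta$. For $d\geq N^{\delta/10}$, the claim therefore follows from Theorem \ref{thm:inputs}(ii) on a larger domain, the equation $1+z\msc+\msc^2=0$, and a union bound over a net.

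Assume from now on that $d\leq N^{\delta/10}$. Fix $L$, $n\in\mathbb N$, and $z\in\bD_\delta$.

\emph{Step 1.} We claim that every graph which is $2L$-tame at $z$ satisfies
\begin{equation}\label{XS}
X\leq CS,\qquad S:=q^2\av{\omega^2+\omega'^2}+N^{-2}.
\end{equation}
Apply $\av\cdot_i$ to the first line of \eqref{pt2}, and insert \eqref{av1} and \eqref{g}. This gives
\[
r_i:=\theta-g^2+(\theta z+m)G_{ii}=O\big(|\av{x_j}_i|+q\av{\omega+\omega'}_i+\av\xi_i/q+1/N\big).
\]
By \eqref{av2} and \eqref{ward}, $N^{-1}\sum_i|r_i|^2\leq C(S+X/q^2)$. Since $X=O(1)$, we may assume that $S$ is smaller than a small constant. Then $r:=N^{-1}\sum_ir_i=\theta-g^2+(\theta z+m)m$ has modulus at most $1/2$, which forces $|\theta z+m|\geq c$. As $(\theta z+m)x_i=r_i-r$, we get $X\leq C(S+X/q^2)$, and \eqref{XS} follows.

Let $\cB_0$ be the set of graphs which are $L$-tame at $z$ and have $X\geq N^{-\delta/2}$. By \eqref{step}, one switching changes $X$ by $O(N^{-\delta})$. So the graphs in $\cB_n$ are $2L$-tame and have $X\geq N^{-\delta/2}/2$. For these graphs $\av{\omega^2}\leq CN^{-\delta}$ by \eqref{ward}, and hence $\av{\omega'^2}\geq cN^{-3\delta/5}$ by \eqref{XS}. Lemma \ref{lem:count} with $f=\omega^2$ yields
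\begin{equation}\label{w1}
\P\big(A\text{ is $L$-tame at }z,\ X\geq N^{-\delta/2}\big)=O(N^{-2n\delta/5}).
\end{equation}

\emph{Step 2.} Fix vertices $i,a$. Now let $\cB_0$ be the set of graphs which are $L$-tame at $z$ and have $X\leq N^{-\delta/2}$ and $|Q_{ia}|\geq\varepsilon/2$. By \eqref{step}, the graphs in $\cB_n$ are $2L$-tame, with $X\leq2N^{-\delta/2}$ and $|Q_{ia}|\geq\varepsilon/4$. Take
\[
f:=|G_{ak}|+|G_{al}|+|G_{jk}|+|x_k|,\qquad\text{so that}\qquad f'=|G'_{aj}|+|G'_{al}|+|G'_{jk}|+|G'_{jj}-m'|.
\]
On $\cB_n$ we have $\av f_i\leq CN^{-\delta/4}$, by \eqref{crude} and the Ward identity. By \eqref{step}, both $G_{aj}$ and $G'_{jj}-m$ are $O(f'+1/q)$. Thus \eqref{res} with $b=j$ gives
\[
qG_{aj}=-mG_{ia}+O(f+qf'+1/q).
\]
On the other hand, \eqref{marg}, \eqref{basic} and $q^2/d\to1$ give
\[
q\av{G_{aj}}_i=\frac qd(AG)_{ia}+O(q^2/N)=\delta_{ia}+zG_{ia}+o(1).
\]
Hence $|Q_{ia}|\leq Cq\av{f'}_i+o(1)$, so that $\av{f'}_i\geq c/q\geq cN^{-\delta/20}$ on $\cB_n$. Lemma \ref{lem:count} gives $\P(\cB_0)=O(N^{-n\delta/5})$. As $n$ is arbitrary, we conclude from this and \eqref{w1} that for every fixed $D$,
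\begin{equation}\label{w2}
\P\Big(A\text{ is $L$-tame at }z,\ \max_{a,b}|Q_{ab}|\geq\varepsilon/2\Big)=O(N^{-D}).
\end{equation}

\emph{Step 3.} Given $D$, choose $L\geq1+10/\delta$ as in Theorem \ref{thm:inputs}(i). Take a rectangular grid in $\bD_\delta$ with mesh of order $N^{-3}$. With probability $1-O(N^{-D})$, we have $\|B\|\leq Lq$ and the event in \eqref{w2} occurs at no grid point. In that case $A$ is $L$-tame at the grid points with $\eta\geq1$. By \eqref{QtoG} and the Lipschitz bound, tameness passes from each grid point to its neighbours. So $\max_{a,b}|Q_{ab}|<\varepsilon/2$ on the whole grid, and the Lipschitz bound gives the claim on $\bD_\delta$.
\end{proof}

\section{Strong self-consistent equation}\label{sec5}

Fix $\delta$ and a large $D$. By Theorem \ref{thm:inputs}(i), Proposition \ref{prop:weak} and \eqref{QtoG}, there are a constant $L$ and an event $\Omega$ with $\P(\Omega^c)=O(N^{-D})$ on which
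\begin{equation}\label{Omega}
A\text{ is $L$-tame at $z$ and }|1+zm+m^2|\leq\tfrac12,\qquad\text{for all }z\in\bD_{\delta/2}.
\end{equation}
Lemma \ref{lem:inv} will always be applied without a cutoff, to functions bounded by a power of $N$ that does not depend on $D$. The resulting expectations are then estimated on $\Omega$, using Section \ref{sec3}. Our bounds are all larger than a fixed negative power of $N$. They therefore absorb the contribution of $\Omega^c$ once $D$ is large enough, and we do not display it.

\subsection{Fluctuations of the entries}

A function $W$ of the graph is a \emph{weight} if $N^{-C}\leq W\leq N^C$, with $C$ independent of $D$, and if $W'-W=O(W/q)$ for all switchings of all $A\in\Omega$.

\begin{lemma}\label{lem:var}
For every weight $W$ and every $z\in\bD_{\delta/2}$, we have $\E W(X+\av{\rho^2})\leq C\,\E W\Phi$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:inv} and \eqref{ward},
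\begin{equation}\label{v1}
\E W\av{\omega^2+\omega'^2}=\E\av{(W+W')\omega^2}\leq C\,\E W\Phi.
\end{equation}
It remains to bound $\E WX$. We apply \eqref{ibp} with
\[
f:=q(G_{ij}-g-G_{ik}),\qquad h:=m\,\overline{x_i}\,W.
\]
By \eqref{av1}, $qg=O(1)$ and $\sum_ix_i=0$, we have $\av{fh}=\theta zmXW+O(W/N)$. Next, $f'=q(G'_{ik}-g'-G'_{ij})$. So Lemma \ref{lem:point}, \eqref{step} and \eqref{g} give
\[
f+f'=-2mx_i-G_{ii}(x_j+x_k)+O(\psi),\qquad f'=O(q\psi),\qquad h'-h=O\big((\psi+|x_i|)W/q\big).
\]
By \eqref{av2} and Cauchy--Schwarz, $\av{\overline{x_i}G_{ii}(x_j+x_k)}=O(X/q)$. Hence \eqref{ibp} becomes
\[
\big|\E(\theta zm+m^2)XW\big|\leq C\,\E W\big(X/q+X^{1/2}\av{\psi^2}^{1/2}+\av{\psi^2}+1/N\big).
\]
On $\Omega$ we have $\re(\theta zm+m^2)\leq-1/3$. By Young's inequality, \eqref{v1} and \eqref{ward},
\[
\E WX\leq C\,\E W\big(\av{\psi^2}+1/N\big)\leq C\,\E W\Phi+Cq^{-2}\,\E WX.
\]
The last term is absorbed by the left side.
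\end{proof}

\subsection{The roots of the polynomial}

Let $\varphi(y):=y/(1-y^2/(d-1))$. If $y+1/y=-z$, then $1+z\varphi(y)=-y\varphi(y)/\theta$, and substitution shows that \eqref{P} vanishes at $m=\varphi(y)$. Therefore
\begin{equation}\label{fac}
P=(1-\theta z^2/d)(m-m_d)(m-\tilde m_d),\qquad m_d:=\varphi(\msc),\quad\tilde m_d:=\varphi(1/\msc).
\end{equation}
The root $m_d=-(z+\msc/\theta)^{-1}$ is the Stieltjes transform of $\mu_d$; see \cite[Section 1.1]{HMY}. Put $\varkappa:=|z^2-4|^{1/2}=|\msc-1/\msc|$. The map $\varphi$ is real on the real axis, and its derivative is $1+O(1/d)$ on bounded sets. So the elementary properties of $\msc$ give, on $\bD_\delta$,
\begin{equation}\label{md}
|m_d-\tilde m_d|\asymp\varkappa,\qquad c\eta\leq\im m_d\asymp-\im\tilde m_d\leq C\varkappa,\qquad\im m_d\asymp\eta/\varkappa\ \text{ if }|E|\geq2.
\end{equation}
Let $\Lambda:=\min(|m-m_d|,|m-\tilde m_d|)$. By \eqref{fac} and \eqref{md}, every graph satisfies
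\begin{equation}\label{stab}
\Lambda^2+\varkappa\Lambda\leq C|P|,\qquad\im m\leq\im m_d+\Lambda,\qquad|\partial_mP|\leq C(\varkappa+|P|^{1/2}).
\end{equation}

\subsection{High moments}

From now on we abbreviate $t:=1/(N\eta)$.

\begin{proposition}\label{prop:mom}
Let $z\in\bD_\delta$, and let $0<\tau\leq10/\delta$ be deterministic, possibly depending on $N$. Suppose that $\max_a\im G_{aa}(z)\leq\tau$ with very high probability. Then for every fixed $n\geq1$,
\[
\|P\|_{2n}\leq C\cE,\qquad\cE:=t\big(\tau\varkappa+\sqrt{\varkappa\im m_d}\big)+t^2.
\]
The bound is uniform over any set of $z$ on which the hypothesis holds uniformly.
\end{proposition}
\begin{proof}
We include the event $\max_a\im G_{aa}(z)\leq\tau$ in $\Omega$. Set
\[
U:=|P|+\cE,\qquad V:=\varkappa+U^{1/2},\qquad F:=P^{n-1}\overline P^{\,n}.
\]
On $\Omega$ we have $|m'-m|\leq C\tau t/q$ by \eqref{step}. Since $P$ is quadratic in $m$, $t\leq U^{1/2}$ and $\tau t\varkappa\leq U$, \eqref{stab} gives
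\[
|P'-P|\leq CV|m'-m|\leq CU/q.
\]
Thus $U^{2n-1}$ and $VU^{2n-2}$ are weights, and $|F'-F|\leq CVU^{2n-2}|m'-m|$.

Let $\hat\rho\equiv\hat\rho(z)$ be the root mean square of $\rho(\zeta)$ over the circle $|\zeta-z|=\eta/2$, which lies in $\bD_{\delta/2}$. By \eqref{exact}, Cauchy's formula and $R=O(q\rho)$,
\begin{equation}\label{dm}
|m'-m|\leq Ct\hat\rho/q.
\end{equation}
Also $R+R'=O(\rho^2)$ and $R'=O(q\rho)$. Now \eqref{ibp} with $f=R$ and $h=F$, together with Lemma \ref{lem:R}, gives
\[
\E|P|^{2n}\leq C\,\E\Big[U^{2n-1}\big(\av{\rho^2}+\Phi\big)+tVU^{2n-2}\av{\rho^2+\hat\rho^2}\Big].
\]
On the circle we have $|\nu_k-\zeta|\geq|\nu_k-z|/2$, and hence $\Phi(\zeta)\leq4\Phi(z)$. Applying Lemma \ref{lem:var} at $z$ and at each $\zeta$, we obtain
\begin{equation}\label{rec}
\E|P|^{2n}\leq C\,\E\big[\Phi U^{2n-1}+t\Phi VU^{2n-2}\big].
\end{equation}
By \eqref{md} and \eqref{stab}, $\Phi\leq Ct(\im m_d+\Lambda)\leq C(\cE U)^{1/2}$. Consequently
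\[
t\Phi U^{1/2}\leq C\cE U,\qquad t\Phi\varkappa\leq Ct^2(\varkappa\im m_d+|P|)\leq C\cE U.
\]
Since $\cE\leq U$, \eqref{rec} yields $\E U^{2n}\leq C\cE^{1/2}\,\E U^{2n-1/2}$. H\"older's inequality gives $\|U\|_{2n}\leq C\cE$.
\end{proof}

\section{Rigidity and edge universality}\label{sec6}

\subsection{Optimal local law}

By Proposition \ref{prop:weak} and \eqref{QtoG}, we may always take $\tau=10/\delta$ in Proposition \ref{prop:mom}. We then use $\Lambda\leq C|P|/\varkappa$ if $\varkappa\geq t$, and $\Lambda\leq C|P|^{1/2}$ otherwise. This gives, for every fixed $n$ and uniformly on $\bD_\delta$,
\begin{equation}\label{Ln}
\|P\|_n\leq C(\varkappa t+t^2),\qquad\|\Lambda\|_n\leq Ct.
\end{equation}

\begin{proposition}\label{prop:law}
Fix $\delta$ and $\varepsilon\in(0,1)$. With very high probability, $|m-m_d|\leq N^\varepsilon/(N\eta)$ for all $z\in\bD_\delta$.
\end{proposition}
\begin{proof}
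By \eqref{Ln}, Markov's inequality and a net, with very high probability $\Lambda\leq N^{\varepsilon/3}t$ on all of $\bD_\delta$. Where $\varkappa\leq N^{\varepsilon/2}t$, the claim follows from $|m-m_d|\leq\Lambda+C\varkappa$. For fixed $E$ the ratio $\varkappa/t$ increases with $\eta$, so the remaining $\eta$ form an interval ending at $1/\delta$. On this interval $|m_d-\tilde m_d|>2\Lambda$, so by continuity the root nearest to $m$ does not change. At $\eta=1/\delta$ that root is $m_d$, since there $\im\tilde m_d\leq-c$ and $\im m>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rig}}

We start with (ii). Let $\eta=N^{-2/3}$ and $|E|=2+sN^{-2/3}\leq1/\delta$, with $s\geq1$. Then $t=N^{-1/3}$ and $\varkappa\geq s^{1/2}t$, and $\varkappa\im m_d\leq Ct^2$ by \eqref{md}.

Apply Proposition \ref{prop:weak} on $\bD_{\delta/2}$, and put $\eta_0:=N^{-1+\delta/2}$. With very high probability, every normalized nontrivial eigenvector $\mathbf u_k$ with $|\nu_k|\leq2/\delta$ satisfies
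\[
|\mathbf u_k(a)|^2\leq\eta_0\im G_{aa}(\nu_k+\ii\eta_0)\leq C\eta_0.
\]
The other eigenvalues contribute at most $\eta$ to $\im G_{aa}(z)$. By Proposition \ref{prop:law}, with very high probability
\[
\max_a\im G_{aa}(z)\leq CN^{\delta/2}\im m(z)+\eta\leq N^{-1/4}.
\]
We can therefore use Proposition \ref{prop:mom} with $\tau=N^{-1/4}$. With \eqref{stab} and $s\leq N^{2/3}/\delta$, it gives
\[
\|\im m\|_{2n}\leq\im m_d+C\cE/\varkappa\leq Ct\big(s^{-1/2}+N^{-1/4}\big)\leq Cts^{-1/3}.
\]
If some $\nu_k$ lies in $[E-\eta,E+\eta]$, then $\im m\geq t/2$. This event thus has probability $O(s^{-2n/3})$. We sum over $s,s+1,s+2,\dots$ and over both signs of $E$, and take $n$ large. If $\delta$ is small enough in terms of $D$, Theorem \ref{thm:inputs}(i) shows that $\max_k|\nu_k|\leq1/\delta-1$ with probability $1-O(N^{-D})$. This proves (ii).

Part (i) is a standard consequence of (ii) and Proposition \ref{prop:law}. The Helffer--Sj\"ostrand argument of \cite[Section 8]{BK} needs only the estimate of Proposition \ref{prop:law}, for all small $\delta,\varepsilon$, and a bounded limiting density. It shows that, with very high probability,
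\[
\big|\#\{k:\nu_k\in\mathcal I\}-N\mu_d(\mathcal I)\big|\leq N^\varepsilon\qquad\text{for all intervals }\mathcal I\subset[-3,3].
\]
By (ii) we may also assume that $\max_k|\nu_k|\leq2+N^{-2/3+\varepsilon}$. Hence $N\mu_d([\nu_k,3])=k-1+O(N^\varepsilon)$. The density of $\mu_d$ is comparable to $\sqrt{4-x^2}$, uniformly in $d$. Let $\hat k:=\min(k-1,N+1-k)$. If $\hat k\geq N^{2\varepsilon}$, we obtain $|\nu_k-\gamma_k|\leq CN^{-2/3+\varepsilon}\hat k^{-1/3}$. Otherwise $\nu_k$ and $\gamma_k$ both lie within $N^{-2/3+2\varepsilon}$ of the same edge. As $\varepsilon$ is arbitrary, (i) follows.\qed

\subsection{Loop equations}

An \emph{edge point} is a number $\pm(2+wN^{-2/3})$, where $w$ lies in a fixed compact subset of $\mathbb C\setminus\mathbb R$. All estimates below are uniform in $w$. The results of Sections \ref{sec3} and \ref{sec5} extend to the lower half-plane by $G(\bar z)=\overline{G(z)}$, where the nonnegative error parameters take the same values at $z$ and $\bar z$. At edge points $t\asymp\varkappa\asymp N^{-1/3}$. So \eqref{Ln} and \eqref{md} give, for every fixed $n$,
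\begin{equation}\label{edge1}
\|P\|_n+\|\Phi\|_n\leq CN^{-2/3},\qquad\|m-m_d\|_n\leq CN^{-1/3}.
\end{equation}
Fix $n$ and edge points $z_1,\dots,z_r$, and set
\[
W:=\Big(1+N^{1/3}\sum_{a=1}^r|m(z_a)-m_d(z_a)|\Big)^n,\qquad\mathsf d_a:=N^{1/3}\big(m'(z_a)-m(z_a)\big).
\]
On $\Omega$ we have $\mathsf d_a=O(1/q)$ by \eqref{step}, so $W$ is a weight. Its moments are bounded by \eqref{edge1}. By Lemma \ref{lem:var}, at every edge point
\begin{equation}\label{edge2}
\E W\big(X+\Phi+\av{\rho^2}+\av{\hat\rho^2}\big)\leq CN^{-2/3}.
\end{equation}
We call a function $F$ of the graph \emph{controlled} if $F=O(W)$, and $F'-F=O(W/q)$ on $\Omega$. Define
\[
K(z,\zeta):=\frac1{N^2}\tr G(z)G(\zeta)=\frac{m(z)-m(\zeta)}{N(z-\zeta)},
\]
so that $K(z,z)=\partial_zm/N$.

\begin{lemma}\label{lem:cov}
Let $z,\zeta$ be edge points and let $F$ be controlled. Then
\begin{align*}
\E F\av{\Gamma(z)\Gamma(\zeta)}&=4\,\E FK(z,\zeta)+o(N^{-2/3}),\\
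q^{-2}\,\E F\av{R(z)R(\zeta)}&=16\,\E FK(z,\zeta)+o(N^{-2/3}).
\end{align*}
\end{lemma}
\begin{proof}
The second claim follows from the first, by $R/q=2\Gamma+O(\rho/q)$ and \eqref{edge2}. Write $Z_1\approx Z_2$ if $\E F(Z_1-Z_2)=o(N^{-2/3})$. In each product below, the first factor is evaluated at $z$ and the second at $\zeta$, and errors are bounded with \eqref{edge2}. Put $y_{ab}:=G_{ab}-g$ and $T:=\av{G_{ik}G_{ik}}$.

By \eqref{pt2} and \eqref{sym}, $y_{ij}=(G_{ik})'+O(\rho/q)$ and $y_{kl}=(G_{jl})'+O(\rho/q)$. Lemma \ref{lem:inv} and $F'=F+O(W/q)$ therefore give
\[
\av{y_{ij}y_{ij}}\approx T,\qquad\av{y_{ij}y_{kl}}\approx\av{G_{ik}G_{jl}}.
\]
By \eqref{av4} and $y_{kl}=O(\rho)$, we have $\av{G_{ik}G_{jl}}\approx\av{G_{ik}y_{kl}}\approx\av{y_{kl}G_{ik}}\approx0$. Now expand $\av{\Gamma\Gamma}$ into sixteen terms, using $\Gamma=y_{ij}+y_{kl}-G_{ik}-G_{jl}$. By \eqref{sym}, the four diagonal terms are $\approx T$ and the others are $\approx0$. Hence $\av{\Gamma\Gamma}\approx4T$.

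It remains to show that $K\approx T$. By \eqref{marg},
\[
\frac1{N\td}\sum_{a,b}\tA_{ab}G_{ab}G_{ab}\approx T,\qquad\frac1{Nd}\sum_{a,b}A_{ab}y_{ab}y_{ab}\approx\av{y_{ij}y_{ij}}\approx T.
\]
Since $g=O(1/q)$, $p/q^2=O(1/N)$ and $p/q=O(N^{-1/2})$,
\[
\frac1{N^2}\sum_{a,b}A_{ab}(G_{ab}G_{ab}-y_{ab}y_{ab})=O\big(N^{-1}+N^{-1/2}\av{\rho(z)+\rho(\zeta)}\big)\approx0.
\]
The terms with $a=b$ contribute $O(1/N)$ to $K=N^{-2}\sum_{a,b}G_{ab}G_{ab}$. Altogether, $K\approx N^{-1}(\td+d)T\approx T$.
\end{proof}

\begin{proposition}\label{prop:loop}
Suppose that $F,F_1,\dots,F_r$ are controlled, and that on $\Omega$
\begin{equation}\label{taylor}
F'-F=\sum_aF_a\mathsf d_a+O\Big(W\sum_a|\mathsf d_a|^2\Big).
\end{equation}
Then for every edge point $z$,
\[
\E\Big[\big(P(z)+K(z,z)\big)F+2N^{-2/3}\sum_aF_a\,\partial_\zeta K(z,\zeta)\big|_{\zeta=z_a}\Big]=o(N^{-2/3}).
\]
\end{proposition}
\begin{proof}
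We evaluate the three terms of \eqref{ibp} for $f=R(z)$ and $h=F$. By Lemma \ref{lem:R},
\[
2q\av\Gamma=\av R+O(\av\rho)=O(|P|+\av\rho+\Phi).
\]
So $\E W|\av\Gamma|^2=o(N^{-2/3})$, by \eqref{edge1} and \eqref{edge2}. Now \eqref{avR} and Lemma \ref{lem:cov} give
\[
2\,\E F\av R=8\,\E F\big(P-K(z,z)\big)+o(N^{-2/3}).
\]
By \eqref{exact}, $R+R'=-R^2/q^2+O(\rho^2/q)$. Hence
\[
\E F\av{R+R'}=-16\,\E FK(z,z)+o(N^{-2/3}).
\]
For the last term, \eqref{dm} gives $\mathsf d_a=O(\hat\rho(z_a)/q)$. Using \eqref{exact}, \eqref{taylor}, $\Delta=1+O(1/q)$ and $\rho=O(1)$, we find
\[
R'(F'-F)=-\frac{N^{-2/3}}{q^2}\sum_aF_aR(z)\,\partial_\zeta R(\zeta)\big|_{\zeta=z_a}+O\Big(\frac Wq\Big(\rho(z)^2+\sum_a\hat\rho(z_a)^2\Big)\Big).
\]
The error contributes $o(N^{-2/3})$ by \eqref{edge2}. By Cauchy's formula, $N^{-2/3}\partial_\zeta|_{\zeta=z_a}$ is an integral over a circle of edge points, against a measure of bounded total variation. Applying Lemma \ref{lem:cov} under this integral, we get
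\[
\E\av{R'(F'-F)}=-16N^{-2/3}\sum_a\E F_a\,\partial_\zeta K(z,\zeta)\big|_{\zeta=z_a}+o(N^{-2/3}).
\]
Inserting the three evaluations into \eqref{ibp} and dividing by $8$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}}

We use the following special case, with $\beta=1$, of the criterion of Bourgade and Huang.

\begin{theorem}[{\cite[Theorem 1.12]{BH}}]\label{thm:BH}
Let $\Xi_N$ be a random configuration of at most $N$ real points, let $b_N\in\mathbb R$, and put $s(w):=b_N+\int(x-w)^{-1}\Xi_N(\dd x)$. Suppose that for every $n\geq1$, uniformly for $w_1,\dots,w_n$ in compact subsets of $\mathbb C\setminus\mathbb R$,
\begin{equation}\label{loop}
\E\bigg[\big(s(w_1)^2-w_1+\partial s(w_1)\big)\prod_{a=2}^ns(w_a)+2\sum_{a=2}^n\partial_{w_a}\frac{s(w_1)-s(w_a)}{w_1-w_a}\prod_{b\neq1,a}s(w_b)\bigg]\longrightarrow0.
\end{equation}
Then $\Xi_N$ converges in distribution, for the vague topology, to the $\mathrm{Airy}_1$ process.
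\end{theorem}

\emph{Growing degree.} Suppose first that $d\to\infty$ and $d\leq N/2$. Define
\[
\Xi_\pm:=\sum_{k=2}^N\delta_{N^{2/3}(\pm\nu_k-2)},\qquad s_\pm(w):=\pm N^{1/3}\Big(m\big(\pm(2+wN^{-2/3})\big)-m_d(\pm2)\Big).
\]
Then $s_\pm$ is the Stieltjes transform of $\Xi_\pm$ plus a real constant. To obtain independence together with convergence, we verify \eqref{loop} for $s_+$ under measures tilted by the other edge. Let $f$ be a fixed finite real linear combination of the kernels $x\mapsto\im(x-w)^{-1}$, and let $\Theta$ be one of
\[
1,\qquad2+\cos\int f\,\dd\Xi_-,\qquad2+\sin\int f\,\dd\Xi_-.
\]
Take $F:=\Theta\prod_{a=2}^ns_+(w_a)$. The integral in $\Theta$ is a linear combination of values $s_-(w)$ and $s_-(\bar w)$. So $F$ is a function of the values of $N^{1/3}m$ at finitely many edge points. Let $F_a$ be its partial derivatives in these values. By Taylor's formula, $F$ and the $F_a$ are controlled and satisfy \eqref{taylor}.

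We apply Proposition \ref{prop:loop} at $z=2+w_1N^{-2/3}$ and multiply by $N^{2/3}$. For edge points $\zeta$ near $-2$ we have $K(z,\zeta)=O(1/N)$ on $\Omega$. By Cauchy's formula, the derivatives of $\Theta$ therefore contribute $O(N^{-1/3})$. For $\zeta=2+wN^{-2/3}$ we have
\[
N^{2/3}K(z,\zeta)=\frac{s_+(w_1)-s_+(w)}{w_1-w},\qquad N^{-2/3}\partial_\zeta=\partial_w.
\]
Finally, $\msc(z)^{\pm1}=-1\pm N^{-1/3}\sqrt{w_1}+O(N^{-2/3})$, and the derivative of $\varphi$ is $1+O(1/d)$. So \eqref{fac} gives
\[
N^{2/3}P(z)=s_+(w_1)^2-w_1+o(1)\big(1+|s_+(w_1)|^2\big).
\]
In view of \eqref{edge1}, this proves \eqref{loop} for $s_+$ under the probability measure $\Theta\,\dd\P/\E\Theta$. By Theorem \ref{thm:BH}, $\Xi_+$ converges to the $\mathrm{Airy}_1$ process under each of these measures. The polynomial \eqref{P} is invariant under $(z,m)\mapsto(-z,-m)$, so the same argument applies to $\Xi_-$.

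Taking linear combinations of the three choices of $\Theta$, we obtain for every real $h\in C_c(\mathbb R)$
\begin{equation}\label{indep}
\E\,\mathrm e^{\ii\int h\,\dd\Xi_++\ii\int f\,\dd\Xi_-}-\E\,\mathrm e^{\ii\int h\,\dd\Xi_+}\;\E\,\mathrm e^{\ii\int f\,\dd\Xi_-}\longrightarrow0.
\end{equation}
Every real function in $C_c(\mathbb R)$ is a limit of such $f$ in the norm $\sup_x(1+x^2)|f(x)|$. To see this, convolve it with a narrow Poisson kernel and take Riemann sums. Moreover, $\E\int(1+x^2)^{-1}\dd\Xi_-=\E\im s_-(\ii)\leq C$ by \eqref{edge1}. Hence \eqref{indep} holds for all real $f\in C_c(\mathbb R)$, and $(\Xi_+,\Xi_-)$ converges to a pair of independent $\mathrm{Airy}_1$ processes. By Theorem \ref{thm:rig}(ii), no point escapes to $+\infty$. Vague convergence therefore implies joint convergence of the $k$ largest points of $\Xi_+$ and $\Xi_-$. Since $c_*\to1$, the theorem follows in this case.

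\emph{General degree.} The complementary graph is a uniform $\td$-regular graph with the same $q$. Its nontrivial eigenvalues are $-1-\lambda_k$, and their normalizations \eqref{norm} are $-\nu_k-1/(Nq)$. By passing to subsequences and complements, we may thus assume that $d\leq\td$, and that $d$ either tends to infinity or is constant. The first case was treated above. In the second, $\nu_k=\lambda_k/\sqrt{d-1}+O(1/N)$. For fixed $d\geq3$, \cite[Theorem 1.2]{HMY} states that $\big((c_*N)^{2/3}(\lambda_{i+1}/\sqrt{d-1}-2)\big)_{i=1}^k$ has the same limit law as the rescaled $k$ largest GOE eigenvalues, and likewise at the lower edge. This completes the proof.\qed

\subsection{Proof of Corollary \ref{cor}}

By \eqref{norm}, the event in question is
\[
\big\{N^{2/3}(\nu_2-2)<r_+,\ N^{2/3}(-\nu_N-2)<r_-\big\},\qquad r_\pm:=N^{2/3}\bigg(2\Big(1-\frac{d+2}N\Big)^{-1/2}-2\pm\frac d{Nq}\bigg).
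\]
We always have $r_\pm\geq(1-1/q)\,dN^{-1/3}$, and $r_\pm=(1+o(1))\,dN^{-1/3}$ if $d=o(N)$. Pass to a subsequence along which $dN^{-1/3}$ converges in $[0,\infty]$. The first claim then follows from Theorem \ref{thm:univ} and the continuity of $F_1$. The second follows from Theorem \ref{thm:rig}(ii) with $s=N^\varepsilon/2$.\qed

\end{document}
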